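\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\Q{\mathbb Q}\newcommand\Z{\mathbb Z}\newcommand\C{\mathbb C}
\newcommand\Qb{\overline{\mathbb Q}}\newcommand\bO{\mathbb O}\newcommand\bT{\mathbb T}
\newcommand\cA{\mathcal A}\newcommand\cC{\mathcal C}\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}\newcommand\cG{\mathcal G}\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}\newcommand\cS{\mathcal S}\newcommand\cT{\mathcal T}
\newcommand\ga{\mathfrak a}\newcommand\gb{\mathfrak b}\newcommand\gp{\mathfrak p}
\newcommand\gl{\mathfrak l}\newcommand\bff{\mathbf f}\newcommand\bfg{\mathbf g}
\newcommand\bM{\mathbf M}\newcommand\Nm{\mathrm N}\newcommand\tL{\widetilde\Lambda}
\newcommand\an{\mathrm{an}}\newcommand\alg{\mathrm{alg}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
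\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Col}{Col}\DeclareMathOperator{\ev}{ev}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem*{thA}{Theorem A}\newtheorem*{thB}{Theorem B}

\title[The Main Conjecture in weight 1]{The Main Conjecture for modular forms of weight 1
and a $p$-adic class number formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $f$ be a newform of weight 1 and $p\geq5$ a prime not dividing its level. We prove the cyclotomic Main Conjecture for $f$ with respect to every Hida family passing through it. The equality is integral if the residual representation is absolutely irreducible, and holds up to a non-zero constant otherwise. The form need not be regular at $p$. The divisibility opposite to Kato's comes from a $p$-adic class number formula for arbitrary finite extensions of an imaginary quadratic field, refined at tame primes so as to avoid Leopoldt's conjecture.
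\end{abstract}
\maketitle

\section*{Introduction}
Let $f$ be a newform of weight 1 and level $N$, let $(\rho,V)$ be its Artin representation, and let $p\nmid N$ be an odd prime. The motive of $f$ has no critical value. Nevertheless, Maksoud \cite{Ma} and Greenberg--Vatsal \cite{GV} attach to a $p$-stabilisation $f_\alpha$ a cyclotomic Selmer group, and a Hida family through $f_\alpha$ provides a $p$-adic $L$-function. Assume that the roots $\alpha,\beta$ of the Hecke polynomial at $p$ are distinct, and that $p$ does not divide the order of the image of $\rho$. Under these hypotheses Maksoud conjectures that $L_p^\alg(f_\alpha)$ and $L_p^\an(f_\alpha)$ generate the same ideal of the Iwasawa algebra $\Lambda$. He proves that the first divides the second in $\Lambda[1/p]$ \cite[Th\'eor\`eme C]{Ma}. He leaves open the non-vanishing of $L_p^\an(f_\alpha)$, and raises the question of the irregular case $\alpha=\beta$ \cite[\S4.4]{Ma}.

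\subsection*{The Main Conjecture}
When $\alpha=\beta$, the smoothness theorem of \cite{BD} fails. Several Hida families may pass through $f_\alpha$, and the Hecke algebra need not be Gorenstein \cite{BeD}. We therefore fix a point $x$ above $f_\alpha$ on the normalisation of a Hida family. It determines a lattice $T$ and a line $V_p^+$ in the $p$-adic realisation of $\rho$, and hence a dual Selmer group $X_\infty(x)$. The line is not assumed to be defined over $\Qb$. The point $x$ also determines an element $L_p^\an(x)\in\Lambda$, up to a constant unit (\S\ref{s:fam}). Under the hypotheses of \cite{Ma}, these are the objects considered there.

\begin{thA}[= Theorem \ref{t:main}]
Let $f$ be any newform of weight $1$, let $p\geq5$ be prime to its level, and let $x$ be as above. Then $X_\infty(x)$ is torsion, and its characteristic series satisfies
\[L_p^\an(x)=c\cdot u\cdot L_p^\alg(x)\]
for a unit $u\in\Lambda^\times$ and a non-zero constant $c$. If $\bar\rho$ is absolutely irreducible, one can take $c=1$.
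\end{thA}

This proves the conjecture of \cite{Ma} for $p\geq5$. It also proves its extension to irregular forms, and more generally to forms with $\alpha\equiv\beta$. The constant $c$ is left undetermined only when the projective image of $\rho$ is dihedral of order $2p^j$. We do not treat $p=3$.

The divisibility opposite to Kato's is usually obtained from Eisenstein congruences on unitary groups. The results of \cite{SU,BSTW,Xu} concern forms with trivial character, and those of \cite{FW} require residual ramification of Steinberg type. Our proof follows instead the pattern of \cite{Ru}, where a class number formula turns divisibilities into equalities.

\subsection*{A $p$-adic class number formula}
Let $K$ be an imaginary quadratic field in which $p=\gp\bar\gp$ splits, and let $\Pi$ be an Artin representation of $G_K$. We twist $\Pi$ by a Hecke character of type $(a,0)$, where $a>0$ tends $p$-adically to $0$. Let $\mathcal L(\Pi,a)$ be the algebraic part of the resulting critical value, and let $\mathfrak f(\Pi)$ be the exponent of the conductor of $\Pi$ at $\gp$.

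\begin{thB}[= Theorem \ref{t:cst}]
Suppose that $\Pi$ has rational character and satisfies the conditions {\bf(loc)}, {\bf(reg)} and {\bf(bd)} of \S\ref{s:cst}. For $a$ close enough to $0$,
\[v(\mathcal L(\Pi,a))+(a-\tfrac12)\,\mathfrak f(\Pi)=c(\Pi),\]
where $c(\Pi)$ is the Euler characteristic of the Selmer complex of $\Pi(1)$ that is strict at $\gp$.
\end{thB}

By Artin's induction theorem one is led to the $\gp$-adic zeta functions of the fields $F\supset K$ \cite{CS,KS}, and to an analogue for them of Colmez's residue formula \cite{Co}. A residue formula does not suffice, because the $\gp$-adic regulator of $F$ involves representations other than $\Pi$ and could vanish. We prove a congruence with tame ramification (Theorem \ref{t:res}), and choose the tame primes so that the corresponding regulator is non-zero. The coherent Eisenstein class that we use is a simple form of that of Kings--Sprang \cite{KS}, and the local cocycles are those of Dasgupta--Spiess \cite{DS}. No form of Leopoldt's or Schanuel's conjecture is used.

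To prove Theorem A, write $\delta$ for the quotient of an analytic $p$-adic $L$-function by its algebraic counterpart. There are three steps.
\begin{enumerate}
\item[(a)] By Kato's theorem, $\delta$ has no pole for $f$, nor for its twist by the quadratic character $\varepsilon_K$.
\item[(b)] By Theorem B, the analogous quotient $\delta_K$ over $K$ has as many zeros as poles, after taking the product over the Galois conjugates of $f$.
\item[(c)] By the reciprocity laws for Beilinson--Flach elements, $\delta_K$ is essentially the product of the two quotients in (a).
\end{enumerate}
The passage to weight 1 in (a) is Maksoud's, and the idea of (c) is taken from \cite{BSTW}.

\subsection*{Notation}
Throughout, $p\geq5$. We fix $\Qb\subset\C\simeq\C_p$. The valuation $v$ satisfies $v(p)=1$, and $\bO$ is the ring of integers of $\C_p$. Coefficients lie in a finite extension $L/\Q_p$ with ring of integers $\cO$, enlarged when necessary. Frobenius elements are arithmetic, groups act contragrediently on Pontryagin duals, and $\kappa$ is the cyclotomic character. The ring $\tL=\cO[[\Z_p^\times]]$ is a product of $p-1$ \emph{branches}, and $\Lambda$ is the trivial branch. The sign $\doteq$ means equality up to a unit, with $p$ not inverted.

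The field $K=\Q(\sqrt{-D})$ has discriminant $-D<-4$ and class number $h_K$. The prime $p$ splits in $K$, and $\gp$ is the prime given by $v$. For an ideal $\ga$ with $\ga^{h_K}=(y)$, put
\[\xi_a(\ga)=y^{a'},\qquad\text{where } a=h_Ka',\quad a'\in(p-1)\Z_{>0}.\]
If $\ga$ is prime to $\gp$, put $\vartheta(\ga)=\log_py$, so that $\xi_a=\exp(a'\vartheta)$. We regard $\vartheta$ as a homomorphism on id\`ele classes. It is unramified outside $\gp$, equals $-h_K\log_p$ on the units at $\gp$, and is non-zero at every prime $\gl\neq\gp$.

We fix an elliptic curve $E$ with complex multiplication by $\cO_K$ over a strictly henselian discrete valuation ring $R\subset\Qb$ dominated by $\bO$. We choose it, together with a generator of its differentials, so that this pair becomes $(\C/\Omega\cO_K,dz)$ over $\C$.

\section{Selmer groups and Selmer complexes}
\subsection{Characteristic series}
Let $\Sigma\ni p$ be a finite set of primes, and $\cA$ a power series ring over $\cO$ in finitely many variables. Let $\cT$ be a finite free $\cA$-module with a continuous action of $G_{\Q,\Sigma}$. Let $\cT^+$ be a $G_{\Q_p}$-stable direct summand, with quotient $\cT^-$. Put $\bT=\cT\otimes\cA[[\Z_p^\times]]$, where $\sigma$ acts on the second factor by $[\kappa(\sigma)]$, and define
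\begin{align*}
C(\cT,\cT^+)&=\Cone\big(R\Gamma(G_{\Q,\Sigma},\bT)\to R\Gamma(\Q_p,\bT^-)\big)[-1],\\
C_K(\cT)&=\Cone\big(R\Gamma(G_{K,\Sigma},\bT)\to R\Gamma(K_\gp,\bT)\big)[-1].
\end{align*}
These complexes are perfect and commute with base change \cite{Ne}. Call such a complex \emph{torsion} if its cohomology is torsion on every branch. In that case write $\Delta(\cT,\cT^+)$, respectively $\Delta_K(\cT)$, for $\prod_i\mathrm{char}(H^i)^{(-1)^i}$. This element computes the determinant of the complex. It is therefore compatible with any specialisation under which the complex remains torsion.

\begin{lemma}\label{l:sel}
Let $\cA=\cO$ and $V_p=T[1/p]$. Suppose that $V_p$ has dimension $2$ and is irreducible over $\Q(\mu_{p^\infty})$, that $T^-$ is unramified, and that $C(T,T^+)$ is torsion. Then the dual Greenberg Selmer group $X$ of $V_p/T$ over $\Q(\mu_{p^\infty})$ is torsion, and
\[\Delta(T,T^+)\doteq\mathrm{char}(X)\prod_{\ell\in\Sigma,\ \ell\neq p}\det\big(1-\ell^{-1}[\ell]\Frob_\ell\mid (V_p)_{I_\ell}\big).\]
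\end{lemma}
\begin{proof}
The factor at $\ell$ is the characteristic series of $H^2(\Q_\ell,\bT)$. Removing these factors replaces $C(T,T^+)$ by the Selmer complex with unramified conditions away from $p$. By irreducibility, its cohomology is finite outside degree 2. By duality \cite[\S\S8.9, 9.6]{Ne}, its $H^2$ has the same characteristic series as the dual of the extended Selmer group of $V_p/T$.

Up to finite groups, the extended Selmer group is an extension of the strict Selmer group by the kernel of $\Frob_p-1$ on $V_p^-/T^-$. By Poitou--Tate duality, the quotient of Greenberg's group by the strict one is, up to finite groups, the cokernel of the same operator. The duals of this kernel and cokernel have the same characteristic series.
\end{proof}

\subsection{Torsion in weight 1}
We use two transcendence theorems. By Baker--Brumer \cite{Br}, $\log_p$ is injective on $\Qb\otimes\cO_M^\times$ for any number field $M$. By Roy \cite[Corollary 2]{Roy}, a $2\times3$ matrix of $\Qb$-linear combinations of $p$-adic logarithms of algebraic numbers has rank 2, provided that its rows, and also its columns, are $\Qb$-linearly independent. Related uses of Roy's theorem occur in \cite{BeD,Ma2}.

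From now on $D>3$ is a prime with $D\nmid N$, $D\equiv3\bmod4$ and $D\equiv-1-p\bmod p^2$. There are infinitely many such $D$. When a form $f$ is given, $\Sigma$ consists of the primes dividing $NDp$.

\begin{lemma}\label{l:tors}
Let $T$ be a stable lattice in $V_p=V\otimes L$. The complex $C(T,T^+)$ is torsion for every $G_{\Q_p}$-stable line $V_p^+$. The complex $C_K(T)$ is torsion for all but finitely many $D$.
\end{lemma}
\begin{proof}
Fix a branch, and a character $\chi$ on it of large conductor $p^c$. Then $V\otimes\chi$ has no invariants under the decomposition groups of $K$ above $\Sigma$. Our congruence on $D$ makes the required bound on $c$ independent of $D$.

Let $\psi\in\{\chi,\chi\varepsilon_K\}$. By Kummer theory and Dirichlet's theorem, the cohomology of $G_{\Q,\Sigma}$ with coefficients in $V_p\psi(1)$ is a line in degree 1. It is spanned by an invariant tensor $e_1\otimes u_1+e_2\otimes u_2$, where $(e_1,e_2)$ is a fixed basis of $V$ and the $u_i$ are $\Qb$-linear combinations of units. The logarithm identifies $H^1(\Q_p,V_p\psi(1))\otimes_L\C_p$ with $V\otimes\C_p$, compatibly with $V_p^+$. It sends this class to
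\[l_\psi=\log_p(u_1)e_1+\log_p(u_2)e_2 .\]
At the point $\chi\kappa$, the first complex is thus rationally acyclic if $l_\chi\notin V_p^+\otimes\C_p$. The second is so if $l_\chi$ and $l_{\chi\varepsilon_K}$ are independent.

The irreducible representations $\rho\otimes\psi$ are pairwise non-isomorphic as $\chi$ and $D$ vary. By Baker--Brumer, the coordinates of all the $l_\psi$ are $\Qb$-linearly independent. By Roy's theorem, no line contains three of the $l_\psi$. Both assertions follow.
\end{proof}

\section{A refined residue formula}
\subsection{Setting and statement}
Let $F/K$ be any extension of finite degree $n$. Write $\Nm$ for its norm and $\mathfrak d$ for its discriminant, and put $O=\cO_F\otimes_{\cO_K}\cO_{K,\gp}$. Let $U\simeq\Z^{n-1}$ be the group of squares in a complement of the torsion of $\cO_F^\times$. Its elements have norm 1.

Let $S$ be a set of $r\geq1$ primes of $F$ not above $\gp$, let $w_0\in S$, and let $h_S$ be the $S$-class number. Choose a complement $\cE'$ of $\cO_F^\times$ in the $S$-units, and put $\cE=U\times\cE'\simeq\Z^{n+r-1}$. Let $\eta$ be a continuous homomorphism from the id\`ele class group of $F$ to a finite abelian group $\cG$, unramified outside $S$. Put
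\[\Theta_S(F,\eta,a)=\Big(\frac{\Gamma(a)}{\Omega^a}\Big)^n\sum_{\gb}\frac{[\eta(\gb)]}{\xi_a(\Nm\gb)}\in\C[\cG],\]
where $\gb$ runs over the integral ideals prime to $S$.

Let $B=\bO[\cG]$, and let $I\subset B$ be generated by $a'$ and the augmentation ideal. The id\`ele class character $\Psi=[\eta]\exp(-a'\vartheta\circ\Nm)$ is congruent to 1 modulo $I$. So each $\Psi_w-1$ is a homomorphism $F_w^\times\to I/I^2$. Finally put
\[\tau_a=\prod_{j=0}^n(2^{an}-2^{n+j}),\]
and note that $\tau_0\neq0$.

\begin{theorem}\label{t:res}
There exist, independently of $S$ and $\eta$,
\begin{itemize}
\item a continuous alternating $n$-form $\vol$ on $O^\times$ with values in $\Z_p$, whose value on a basis of any open subgroup isomorphic to $\Z_p^n$ is a unit times the index of that subgroup;
\item numbers $\gamma_F(a)\in\C_p$ of valuation $(a-\frac12)v(\mathfrak d)$,
\end{itemize}
such that for $a\geq n+3$ the following congruence holds in $B$:
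\[\tau_a[\cO_F^\times:U]\,\gamma_F(a)\,\Theta_S(F,\eta,a)\equiv\pm\tau_0\,h_S\Big(\vol\wedge\bigwedge_{w\in S,\ w\neq w_0}(\Psi_w-1)\Big)(\cE)\pmod{I^r}.\]
The alternating form on the right is evaluated on a basis of $\cE$.
\end{theorem}

\subsection{The Eisenstein class}
Let $F'\subset F^\times$ be the group of elements prime to $\gp$. For a fractional ideal $\gb$ prime to $\gp$, consider the abelian scheme $A_\gb=\gb\otimes_{\cO_K}E$ over $R$. Its complex points are $\C^n/\Omega\gb$, with coordinates $z_i$ indexed by the $K$-embeddings of $F$. Inclusions of such ideals give \'etale isogenies, and $F'$ acts on the resulting projective system.

All the $A_\gb$ have the formal group $O\otimes\widehat E$. Over the completion $W$ of $R$, fix $\widehat E\simeq\widehat{\mathbb G}_m$, with period $\Omega_p\in W^\times$. Fix also a generator $\delta$ of the different of $O$. The characters of the formal group are then
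\[[y]=\exp\Big(\Omega_p^{-1}\sum_iy_iz_i/\delta_i\Big)\qquad(y\in O).\]
Its ring of functions is the ring of measures $W[[O]]$. Its module of $n$-forms is $\cD=W[[O]]\,\omega_0$, where $\omega_0=\bigwedge d\log[y]$, with $y$ running over a basis of $O$. An element $\gamma\in O^\times$ acts by $[y]\mapsto[\gamma y]$ and $\omega_0\mapsto\Nm(\gamma)\omega_0$.

Put $\nabla=\prod_i\partial/\partial z_i$ and $dz=\bigwedge_idz_i$. Define linear forms on $\cD$ by
\begin{gather*}
\ev_a(\varphi\,dz)=(\nabla^{a-1}\varphi)(0),\\
J_a(\mu\,\omega_0)=\int_O\Nm(y)^{a-1}d\mu,\qquad J(\mu\,\omega_0)=\int_{O^\times}\Nm(y)^{-1}d\mu .
\end{gather*}
We have $v(\omega_0/dz)=-\frac12v(\mathfrak d)$ and $v(\Nm\delta)=v(\mathfrak d)$. Hence $J_a=\gamma_F(a)\ev_a$ for a number $\gamma_F(a)$ of the stated valuation. Moreover $J_a\circ\gamma=\Nm(\gamma)^aJ_a$, the form $J$ is $O^\times$-invariant, and $J_a\equiv J\bmod a'$.

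Let $\cS$ be the group of $\Z$-valued Schwartz functions on the finite ad\`eles of $F$ away from $\gp$, with $(\gamma\Phi)(\lambda)=\Phi(\gamma\lambda)$. Evaluation at $0$ gives an exact sequence of $F'$-modules
\[0\to\cS'\to\cS\to\Z\to0,\]
with class $\partial\in\Ext^1_{F'}(\Z,\cS')$. A $\gb$-periodic $\Phi\in\cS$ defines the cycle $\sum\Phi(\lambda)(\Omega\lambda)$ on $A_\gb$, where $\lambda$ runs over the $\gp$-integral elements of $F$ modulo $\gb$. These torsion sections lie in the kernels of \'etale isogenies. So they are defined over $R$ and are pairwise disjoint.

On a regular scheme the Cousin complex of a line bundle is a flasque resolution, functorial for flat morphisms. Let $\cC$ be the direct limit over $\gb$ of the global sections of the Cousin complexes of $\Omega^n_{A_\gb/R}$. Let $\cC_0$ be the Cousin resolution of $\cD$ on $\mathrm{Spec}\,W[[O]]$. Fundamental classes and restriction give $F'$-equivariant maps of complexes
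\[\cS[-n]\xrightarrow{\ \mathrm{cl}\ }\cC\xrightarrow{\ \mathrm{loc}\ }\cC_0,\qquad \mathrm{loc}\,\mathrm{cl}(\Phi)=\Phi(0)\cdot\mathrm{cl}(0).\]
The invariant cocycle $\mathrm{cl}(0)$ defines the \emph{Euler class} $e\in H^n(F',\cD)$.

The element $\langle2\rangle$ of $F'$ acts on $H^j(\cC)$ by $2^{n+j}$. Hence $\tau=\prod_{j=0}^n(\langle2\rangle-2^{n+j})$ kills $\cC$ in the derived category of $\Z[F']$-modules. Take an exact sequence $0\to P'\to P\to P''\to0$ of projective resolutions of $\cS'$, $\cS$ and $\Z$. Choose a null-homotopy $H$ of $\tau\,\mathrm{cl}:P[-n]\to\cC$.

The coboundary of $\mathrm{loc}\circ H$ is $\tau_0\,\mathrm{cl}(0)$ composed with $P\to\Z$. Its restriction to $P'$ vanishes, so $\mathrm{loc}\circ H$ defines a class
\begin{equation}\label{e:eis}
\Eis\in\Ext^{n-1}_{F'}(\cS',\cD),\qquad\text{with}\qquad\Eis\circ\,\partial=\pm\tau_0\,e .
\end{equation}

\subsection{Special values}
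A $U$-invariant $\Phi\in\cS'$ gives a class $\Eis(\Phi)\in H^{n-1}(U,\cD)$. We identify $H^{n-1}(U,\C)$ with $\C$.

\begin{lemma}\label{l:val}
For $a\geq n+3$ we have
\[\ev_a\Eis(\Phi)=\pm\tau_a\Big(\frac{\Gamma(a)}{\Omega^a}\Big)^n\sum_{\lambda\bmod U}\Phi(\lambda)\,\Nm(\lambda)^{-a},\]
where $\lambda\neq0$ is $\gp$-integral and the sign is independent of $\Phi$.
\end{lemma}
\begin{proof}
Put $Z=\tau\Phi$. The trivial $U$-module has a finite free resolution. Hence, for some $A=A_\gb$, the homotopy $H$ gives a class $\epsilon\in H^{n-1}_U(A\smallsetminus|Z|,\Omega^n)$ which restricts to $\Eis(\Phi)$. Its residue is $\pm Z$ in
\[H^n_{U,|Z|}(A,\Omega^n)=H^n_{|Z|}(A,\Omega^n)^U .\]
The operator $\nabla$ is $U$-equivariant on $\Omega^n=\cO_A\,dz$. We must compute the restriction of $\nabla^{a-1}\epsilon$ to the origin, and we may do so analytically.

The group $U$ acts freely and cocompactly on $\mathbb X=\mathbb R_{>0}^n/\mathbb R_{>0}$ by $r_i\mapsto|u_i|^{-2}r_i$. Equivariant cohomology is computed by invariant forms on the product with $\mathbb X$, with differential $\bar\partial+d_{\mathbb X}$. Put $s_i=r_i\bar z_i/\sum_jr_j|z_j|^2$ and
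\[\beta=(n-1)!\sum_i(-1)^{i-1}s_i\,ds_1\wedge\dots\widehat{ds_i}\dots\wedge ds_n\wedge dz .\]
This form is $U$-invariant, and it is closed because $\sum s_iz_i=1$. For fixed $r$ it is the Bochner--Martinelli form, whose residue is $\pm\mathrm{cl}(0)$.

The coefficients of $\nabla^2\beta$ are $O(|z|^{-3n})$ at infinity. So the series
\[\epsilon'=\sum_\lambda Z(\lambda)(\nabla^2\beta)(z-\Omega\lambda)\]
converges, and up to sign it has the same residue as $\nabla^2\epsilon$. The difference comes from $H^{n-1}_U(A,\Omega^n)$. This group is killed by $\nabla^n$, since $\nabla$ kills each $H^j(A,\Omega^n)$. Therefore $\nabla^{a-1}\epsilon=\pm\nabla^{a-3}\epsilon'$.

The component of $\nabla^{a-1}\beta$ of top degree along $\mathbb X$ is
\[\pm\Gamma(na)\,\frac{\prod_ir_i^{a-1}\bar z_i^{\,a}}{(\sum_ir_i|z_i|^2)^{na}}\sum_i(-1)^{i-1}r_i\,dr_1\wedge\dots\widehat{dr_i}\dots\wedge dr_n\wedge dz .\]
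Its integral over $\mathbb X$ is a Dirichlet integral, absolutely convergent and equal to $\pm\Gamma(a)^n(z_1\cdots z_n)^{-a}dz$. Unfolding the integral over $\mathbb X/U$ gives $\pm(\Gamma(a)\Omega^{-a})^n\sum Z(\lambda)\Nm(\lambda)^{-a}$. Finally $\langle2\rangle$ multiplies such a sum by $2^{an}$, which accounts for $\tau_a$.
\end{proof}

\subsection{The Euler class}
\begin{lemma}\label{l:euler}
The class $J(e)$ comes from a continuous class in $H^n(O^\times,\Z_p)$. The associated alternating form $\vol$ has the property stated in Theorem \ref{t:res}.
\end{lemma}
\begin{proof}
The question concerns only the formal torus, so we may replace $W$ by $\Z_p$. The affine group $O\rtimes O^\times$ acts continuously on $\cD$, translation by $y$ being multiplication by $[y]$. By the Koszul resolution, the groups
\[H^i(O,\cD)=\Ext^i_{\Z_p[[O]]}(\Z_p,\cD)\]
vanish for $i\neq n$, and are free on the fundamental class for $i=n$. By Hochschild--Serre, this class has a unique equivariant lift for any subgroup of $O^\times$, whether profinite or discrete. Hence $e$ is the restriction of a continuous class $\tilde e\in H^n(O\rtimes O^\times,\cD)$.

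Fix a continuous cocycle for $\tilde e$, and evaluate it on commuting $n$-tuples by antisymmetrisation. On the translations by a basis $y_1,\dots,y_n$ of $O$, the result is a measure whose total mass is a unit.

Let $O_j=1+p^jO$. The subgroup $p^jO\rtimes O_j$ preserves the coset $O_j$. By Shapiro's lemma, the component of $\tilde e$ supported on this coset generates the corresponding $H^n$. The bijection $O\to O_j$, $y\mapsto1+p^jy$, therefore identifies this component with a unit multiple of $\tilde e|_{O\rtimes O_j}$. It transforms multiplication by $1+p^jy_i$ into
\[y\longmapsto(1+p^jy_i)y+y_i .\]
As $j\to\infty$ these maps tend to the translations by the $y_i$. So for large $j$ our component, evaluated on the basis $(1+p^jy_i)$ of $O_j$, has unit total mass.

Since $\Nm\equiv1\bmod p$ on $O_j$, this coset contributes a unit to the value of $J(\tilde e)$ on that basis. All the cosets of $O_j$ in $O^\times$ contribute equally, because $J$ and $\tilde e|_{O_j}$ are $O^\times$-invariant. This proves the claim for $O_j$. The general case follows by multilinearity.
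\end{proof}

\subsection{Proof of the residue formula}
For $w\in S$, let $\cE$ act on $B$-valued functions on $F_w$ by $(\gamma\Phi)(y)=\Psi_w(\gamma)\Phi(\gamma y)$. Then
\[c_w(\gamma)=\Psi_w^{-1}\cdot(1_{\gamma^{-1}\cO_w}-1_{\cO_w})\]
is a 1-cocycle whose values have compact support in $F_w^\times$. For $\ga$ prime to $\gp S$, let $1_\ga$ be its characteristic function away from $\gp S$, and put
\[c_\ga=\Psi(\ga)^{-1}\,1_\ga\otimes\bigcup_{w\in S}c_w .\]
This is an $r$-cocycle with values in $\cS'\otimes B$, twisted by the character $\prod_{w\in S}\Psi_w=\Nm^{-a}$ of $\cE$. We thus obtain
\[\theta=\sum_\ga J_a(\Eis\cup\,c_\ga)\in H^{n+r-1}(\cE,B)=B,\]
where $\ga$ runs over the $S$-ideal classes. We compute $\theta$ in two ways.

Without the factors $\Psi_w^{-1}$, the class $\bigcup c_w$ is the pull-back under the valuations of a generator of $H^r(\Z^S,C_c(\Z^S,\Z))$. Its cap product with the fundamental class of $\cE'$ is, up to sign, the characteristic function of a fundamental domain for $\cE'$ in $\Z^S$. Now the integral ideals $\gb$ prime to $S$ are the prime-to-$S$ parts of the ideals $\lambda\ga^{-1}$, where $\lambda\in\ga\cO_{F,S}$ is non-zero and taken modulo $S$-units. For these,
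\[[\eta(\gb)]\,\xi_a(\Nm\gb)^{-1}=\Psi(\ga)^{-1}\prod_{w\in S}\Psi_w(\lambda)^{-1}\cdot\Nm(\lambda)^{-a}.\]
By Lemma \ref{l:val}, $\pm\theta$ is the left side of Theorem \ref{t:res}.

For $w\neq w_0$ we may replace $c_w$ by the cohomologous cocycle $c'_w=c_w-d1_{\cO_w}$, because the factor $c_{w_0}$ keeps all cochains inside $\cS'\otimes B$. The cocycle $c'_w$ has values in $I$, and $c'_w(\gamma)(0)=1-\Psi_w(\gamma)$. So $\theta\in I^{r-1}$. Its class modulo $I^r$ can be computed with coefficients in $I^{r-1}/I^r$. There all the twists are trivial, $J_a=J$, and $c_{w_0}=d1_{\cO_{w_0}}$.

With these coefficients, $c_\ga$ is up to sign the coboundary of the $\cS$-valued cochain $1_\ga\otimes1_{\cO_{w_0}}\otimes\bigcup c'_w$. Its class is therefore $\pm\partial\cup\bigcup_{w\neq w_0}(\Psi_w-1)$, for each of the $h_S$ classes $\ga$. By \eqref{e:eis} and Lemma \ref{l:euler}, $\pm\theta$ is congruent to the right side. \qed

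\section{The constant term for rational characters}
\subsection{Setting and statement}\label{s:cst}
Let $\Pi$ be an Artin representation of $G_{K,\Sigma}$. It factors through $G=\Gal(M/K)$, where $M$ is Galois over $\Q$ and unramified over $K$ outside $\Sigma$. In this section $S$ is the set of primes of $K$ above $\Sigma$ other than $\gp$. Put
\[\mathcal L(\Pi,a)=\Big(\frac{\Gamma(a)}{\Omega^a}\Big)^{\dim\Pi}\prod_{\gl\notin S}\det\big(1-\Pi(\Frob_\gl)\,\xi_a(\gl)^{-1}\big)^{-1},\]
with the usual convention at $\gp$. For a prime $q\notin\Sigma$, define $\Theta_q(\Pi,a)\in\C[(\Z/q)^\times]$ in the same way, omitting the primes $\gl\mid q$ and multiplying $\xi_a(\gl)^{-1}$ by $[\#(\cO_K/\gl)]$. Consider the following conditions.
\begin{itemize}
\item[\bf(loc)] $\Pi$ has no non-zero invariants under the decomposition groups above $\Sigma$.
\item[\bf(reg)] The map $\log:\cO_M^\times\otimes\Q_p\to M_\gp=M\otimes_KK_\gp$ is injective on the isotypic components of the constituents of $\Pi$.
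\item[\bf(bd)] For each $a$, the coefficients of $\Theta_q(\Pi,a)$ are $p$-adically bounded independently of $q$.
\end{itemize}
For an $\cO[G]$-lattice $T$, put
\[C_T=\Cone\big(R\Gamma(G_{K,\Sigma},T(1))\to R\Gamma(K_\gp,T(1))\big)[-1].\]
If $T$ is a lattice in $\Pi$ and $C_T$ has finite cohomology, put
\[c(\Pi)=\sum_i(-1)^i\,v\big(\mathrm{Fitt}_\cO H^i(C_T)\big).\]
Suppose that $\Pi$ has rational character and satisfies {\bf(loc)}. The proof of Lemma \ref{l:ec} shows that this finiteness is then equivalent to {\bf(reg)}, and that $c(\Pi)$ does not depend on $T$.

\begin{theorem}\label{t:cst}
If $\Pi$ has rational character and satisfies {\bf(loc)}, {\bf(reg)} and {\bf(bd)}, then
\[v(\mathcal L(\Pi,a))+(a-\tfrac12)\,\mathfrak f(\Pi)=c(\Pi)\]
whenever $v(a)$ is large enough.
\end{theorem}

By Artin's theorem there are integers $d>0$ and $n_i$, and fields $K\subset F_i\subset M$, such that
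\begin{equation}\label{e:artin}
d\,\Pi=\sum_in_i\Ind_{F_i}^K1 .
\end{equation}

Let $K\subset F\subset M$, and let $S'\supset S$ be a finite set of primes of $K$ not containing $\gp$. Write $E_{S'}(F)$ for the $S'$-units of $F$ tensored with $\Q_p$. Write $Y_{S'}(F)$ for the $\Q_p$-space on the primes above $S'$, and $X_{S'}(F)$ for the kernel of the sum of the coordinates, which we denote by $\deg$. We identify these spaces with the $\Gal(M/F)$-invariants of the spaces for $M$, using $w\mapsto\sum_{w'|w}[M_{w'}:F_w]\,w'$.

For a $G$-map $\phi:E_{S'}(M)\to M_\gp\oplus X_{S'}(M)$, put
\[R_F(\phi)=\frac{h_{S'}(F)}{[\cO_F^\times:U]}\,\det\big(\phi\mid E_{S'}(F)\big).\]
The determinant is taken with respect to a basis of $\cE$, the form $\vol$, and a $\Z$-basis of the divisors of degree 0.

\subsection{Auxiliary primes}
Let $y$ generate $M_\gp$ over $\Q_p[G]$. Put $\bar y=-\Tr(y)/\#G\in\Q_p\subset M_{\bar\gp}$, and let $\nu:\cO_M^\times\to\Z_p$ be a homomorphism.

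\begin{lemma}\label{l:cheb}
After multiplying $y$ and $\nu$ by a non-zero integer, the following holds for every $m\geq1$. There is a prime $q_m\equiv1\bmod p^m$, outside $\Sigma$ and totally split in $M$, with a prime factor $(\pi_m)$ in $M$ such that
\[\pi_m\equiv\exp(y,\bar y)\pmod{p^m}.\]
There is also a homomorphism $\eta_m:(\Z/q_m)^\times\to\Z/p^m$ such that $\eta_m(u\bmod\pi_m)\equiv\nu(u)$ for all $u\in\cO_M^\times$.
\end{lemma}
\begin{proof}
Scale $y$ so that the exponential converges. Let $M_m$ be the ray class field of $M$ modulo $p^m$, and let $M'_m$ be obtained from it by adjoining the $p^m$-th roots of $\cO_M^\times$. Let $w$ be the number of roots of unity in $M$.

As $M_m/M$ is abelian, $w$ kills $H^1(M_m/M,\mu_{p^m})$. So if a unit $u$ is a $p^m$-th power in $M_m$, then $u^w$ is one in $M$. By Kummer theory, every element of $w\Hom(\cO_M^\times,\mu_{p^m})$ comes from $\Gal(M'_m/M_m)$.

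Let $\sigma\in\Gal(M'_m/M)$ lift the Artin symbol of a principal ideal with a generator congruent to $\exp(y,\bar y)$. It fixes $\mu_{p^m}$, since $(y,\bar y)$ has trace 0. The Kummer homomorphism of $\sigma^w$ is divisible by $w$. After modifying $\sigma^w$ by an element of $\Gal(M'_m/M_m)$, we may take it to be $w\nu$. Chebotarev's theorem gives a prime of degree one with this Frobenius element. Taking for $\eta_m$ the power residue symbol proves the lemma for $(wy,w\nu)$.
\end{proof}

Let $S_m=S\cup\{\gl\mid q_m\}$. The $S_m$-units of $M$ are the direct product of the $S$-units and of the free group on the conjugates of $\pi_m$. So we may identify the modules attached to $S_m$ for all $m$. Also $h_{S_m}(F)=h_S(F)$ for all $F$.

Compose $\eta_m$ and $\vartheta$ with norms to obtain homomorphisms on the id\`ele classes of $M$. Let $t$ be a variable and $\psi=pt\eta_m-\vartheta$. After passing to a subsequence, the maps $u\mapsto(\log u,(\psi_w(u))_w)$ converge to a $G$-map
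\[\phi_t=\phi_0+t\phi_1:E_{S_m}(M)\longrightarrow M_\gp\oplus Y_{S_m}(M).\]
By the product formula it takes values in the hyperplane $\{(b,z):h_K\Tr b+\deg z=0\}$. We identify this hyperplane with $M_\gp\oplus X_{S_m}(M)$ by $(b,z)\mapsto(b,z-\deg(z)z_0)$, where $z_0\in Y_S(M)$ is $G$-invariant of degree 1.

Over a given $F$, changing the divisor of degree 1 changes this identification by a unipotent automorphism. Hence the determinant in $R_F(\phi_t)$ is also obtained by omitting one coordinate $w_0$, as in Theorem \ref{t:res}. Note finally that the values of $\vartheta$ at the two primes of $K$ above $q_m$ tend to $\pm\vartheta_0$, where $\vartheta_0=h_K\Tr y\neq0$.

\begin{lemma}\label{l:nonzero}
One can choose $\nu$ so that the polynomial $R_F(\phi_t)$ is non-zero for every $F$.
\end{lemma}
\begin{proof}
It suffices that $\phi_1$ induce an isomorphism $\ker\phi_0\to\mathrm{coker}\,\phi_0$. The $w$-coordinate of $\phi_0$ is a non-zero multiple of $\mathrm{ord}_w$. So these two spaces are the kernel and cokernel of
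\[\log:\cO_M^\times\otimes\Q_p\to M_\gp^{\Tr=0}.\]
By Dirichlet's theorem the source and target are isomorphic $G$-modules. Hence so are the kernel and the cokernel.

Let $u$ be a unit and $g\in\Gal(M/\Q)$. The coordinate of $\phi_1(u)$ at $(g\pi_m)$ is $-p\nu(g^{-1}u)$, and its other coordinates vanish. We eliminate these coordinates using the vectors $\phi_0(g\pi_m)$. For $g\notin G$ the logarithm of $g\pi_m$ tends to the constant $\bar y$, and these terms add up to 0 because $u$ has norm $\pm1$. So the class of $\phi_1(u)$ in the cokernel is a fixed non-zero multiple of
\[\sum_{g\in G}\nu(g^{-1}u)\,gy .\]
Up to a scalar, every $G$-map $\cO_M^\times\otimes\Q_p\to M_\gp$ has this form. We choose one that induces the required isomorphism.
\end{proof}

\subsection{Euler characteristics}
\begin{lemma}\label{l:ec}
The rational function $P(t)=\prod_iR_{F_i}(\phi_t)^{n_i}$ is a polynomial, and
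\[v(P(0))=d\,c(\Pi)+2d\dim\Pi\cdot v(\vartheta_0).\]
\end{lemma}
\begin{proof}
For any $G$-isomorphism $\phi$, the decomposition into isotypic components and \eqref{e:artin} give
\[\prod_iR_{F_i}(\phi)^{n_i}=\text{constant}\cdot\det\big(\Hom_G(\Pi,\phi)\big)^d .\]
So $P$ is a polynomial, and $P(0)$ can be computed with any $G$-isomorphism that agrees with $\phi_0$ on the constituents of $\Pi$.

Write $C_F$ for the complex $C_T$ with $T=\Ind_F^K\Z_p$. By Kummer theory and the description of the Brauer group, its cohomology lies in degrees 1 and 2, and there is an exact sequence
\begin{equation}\label{e:cft}
0\to H^1(C_F)\to\cO_{F,S}^\times\otimes\Z_p\to O^\times\widehat\otimes\,\Z_p\to H^2(C_F)\to Q\to0 .
\end{equation}
Here $Q$ is an extension of the $\Z_p$-module of divisors of degree 0 above $S$ by the $p$-part of the $S$-class group. In particular there is a $G$-isomorphism
\[\iota:H^1(C_M)[1/p]\to H^2(C_M)[1/p].\]

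The complex $C_M$ is perfect over $\Z_p[G]$, and $C_T$ is obtained from it by tensoring with $T$ and taking invariants. So $\iota$ trivialises the determinant of each $C_T[1/p]$. This defines an Euler characteristic $c(T,\iota)\in\Q$, equal to the usual one when the cohomology is finite. The sums of the even and of the odd terms of $C_M$ are projective and rationally isomorphic, hence isomorphic. Therefore $c(T,\iota)$ is the valuation of the determinant on $T[1/p]$ of one fixed element of $K_1(\Q_p[G])$. It is thus additive in the character of $T$.

Using equivariant splittings, extend $\iota$ to a map $E_S(M)\to M_\gp\oplus X_S(M)$, and put $\phi=(\log,0)+\iota$. This is an isomorphism, and by {\bf(loc)} and {\bf(reg)} it agrees with $\phi_0$ on the constituents of $\Pi$. On a basis of $O^\times$ modulo torsion, $\vol$ is a unit times the order of the torsion subgroup. Hence \eqref{e:cft} gives $c(\Ind_F^K\Z_p,\iota)=v(R_F(\phi))$, and so
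\[\sum_in_i\,v(R_{F_i}(\phi))=d\,c(\Pi).\]
Finally extend $\phi$ to $E_{S_m}(M)$ by using $\phi_0$ on the conjugates of $\pi_m$. This multiplies $R_F(\phi)$ by $\pm\vartheta_0^{2[F:K]}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:cst}}
We work in the Tate algebra $\C_p\langle t\rangle$, whose Gauss norm is multiplicative. Send $\C_p[\Z/p^m]$ to it by
\[[j]\mapsto\exp(pa'jt)\qquad(0\leq j<p^m).\]
On integral elements this is a ring homomorphism modulo $p^m$. Let $\Theta_{F,m}$ be the image of $\gamma_F(a)\Theta_{S_m}(F,\eta_m,a)$. Let $\Theta_{\Pi,m}$ be the image of $\Theta_{q_m}(\Pi,a)$, pushed forward by $\eta_m$. Write $r_F$ for the number of primes of $F$ above $S_m$.

For $v(a)$ large, and $m$ large in terms of $a$, Theorem \ref{t:res} gives
\[\Theta_{F,m}=(a')^{r_F-1}\big(\pm R_F(\phi_t)+O(a)\big).\]
The implied constant is independent of $a$ and $m$.

Put $\gamma=\prod\gamma_{F_i}(a)^{n_i}$. Its valuation is $d(a-\frac12)\mathfrak f(\Pi)$, by the conductor--discriminant formula. The Artin formalism gives an identity in the group ring. By {\bf(bd)} it follows that, for fixed $a$,
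\[\prod_{n_i>0}\Theta_{F_i,m}^{n_i}-\gamma\,\Theta_{\Pi,m}^d\prod_{n_i<0}\Theta_{F_i,m}^{-n_i}\longrightarrow0\qquad(m\to\infty).\]
By {\bf(loc)} we have $\sum n_i(r_{F_i}-1)=2d\dim\Pi$. Lemma \ref{l:nonzero} now allows us to divide, and for large $m$ we get
\[\gamma\,\Theta_{\Pi,m}^d=(a')^{2d\dim\Pi}\big(\pm P(t)+O(a)\big).\]
Both $\Theta_{\Pi,m}$ and $P$ lie in the Tate algebra, so we may put $t=0$. The value $\Theta_{\Pi,m}(0)$ is $\mathcal L(\Pi,a)$ times $\prod_{\gl|q_m}(1-\xi_a(\gl)^{-1})^{\dim\Pi}$. This product has valuation $2\dim\Pi\cdot v(a'\vartheta_0)$. The theorem follows from Lemma \ref{l:ec}. \qed

\subsection{Boundedness in weight 1}
Let $g_a$ be the theta series of $\xi_a$. It is a newform of weight $a+1$, level $D$ and character $\varepsilon_K$.

\begin{lemma}\label{l:bd}
If $\chi\neq1$ has $p$-power conductor, then $(\rho\otimes\chi)|_{G_K}$ satisfies {\bf(bd)}.
\end{lemma}
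\begin{proof}
Let $f'$ be $f\otimes\chi$ with its Euler factors at $\Sigma$ removed. Let $\varepsilon'$ be its character, and let $N'$ be a level for it whose prime factors are the elements of $\Sigma$. For a character $\eta$ modulo $q$, let $f'_\eta$ be the naive twist. Put $\psi=\varepsilon_K\varepsilon'\eta^2$, viewed modulo $N'q^2$, and
\[E_\eta(z)=(2\pi i)^{-a}\sum_{(b,c)\neq(0,0)}\psi(c)\,(bN'q^2z+c)^{-a}.\]
The number $\eta(\Theta_q)$ is a fixed multiple of $L(f'_\eta\otimes g_a,a)$. By \cite[(2.4)]{Sh}, it is therefore a fixed multiple of the unnormalised Petersson product of $g_a$ and $f'_\eta E_\eta$ on $\Gamma_0(N'q^2)$.

The part of $E_\eta$ with $c$ in a given invertible class modulo $N'q^2$ has Fourier coefficients bounded independently of $q$. This includes the constant term, which is $(N'q^2)^{-a}/\Gamma(a)$ times an integral polynomial in $(1-\zeta)^{-1}$, for a root of unity $\zeta$ of order $N'q^2$. Hence $f'_\eta E_\eta=\sum_j\eta(j)F_j$, for forms $F_j$ of character $\varepsilon_K$ with uniformly bounded Fourier coefficients.

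The trace to $\Gamma_0(N')$ can be computed with representatives in $\Gamma(N')$. These preserve $p$-integrality of Fourier expansions \cite[VII.3.12]{DR}. So the traces of the $F_j$ form a bounded subset of a fixed finite-dimensional space, on which the product with $g_a$ is a fixed linear form.
\end{proof}

\section{Iwasawa theory of modular forms of weight 1}
\subsection{Hida families and $p$-adic $L$-functions}\label{s:fam}
Let $\bff$ be a primitive Hida family through $f_\alpha$; one exists by \cite{Wi}. Let $\mathbb I$ be the normalisation of its coefficient ring, and $x$ a point of $\mathbb I$ above $f_\alpha$. Put
\[\bM=\varprojlim_rH_1(X_1(Np^r),\text{cusps},\Z_p)^{\mathrm{ord}}.\]
This is a module over the ordinary Hecke algebra $\mathbb H$, with an action of $G_\Q$.

The ring $\mathbb I_x$ is a discrete valuation ring. The torsion-free quotient of $\bM\otimes_{\mathbb H}\mathbb I_x$ is free of rank 2, and its fibre at $x$ is $V_p$. Its ordinary filtration gives a line $V_p^+$, and $\bM$ generates a lattice $T\subset V_p$.

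As in \cite[\S4.7]{Ma}, a small disc around $x$ gives a map $\mathbb I\to\cA=\cO[[Y]]$, with $x$ at $Y=0$. There are points $y_j\to0$ at which $\bff$ specialises to the ordinary stabilisation of a newform $h_j$ of level $N$ and weight $k_j\geq3$. Let $\cT$ be the torsion-free quotient of $\bM\otimes_{\mathbb H}\cA$. Lift a basis of $T$ to a basis over $\mathbb I_x$ adapted to the filtration. On a small enough disc, the generators of $\bM$ have integral coordinates in this basis. Then $\cT$ is free, its ordinary line $\cT^+$ is a direct summand, and $\cT/Y\cT=T$.

Let $\Phi^\pm$ be a basis of $\Hom(\cT,\cA)$ made of eigenvectors for complex conjugation. Applying it to the universal modular symbol gives the Mazur--Kitagawa functions $L_p(\bff,\varepsilon)\in\cA[[\Z_p^\times]]$, for $\varepsilon\in\{1,\varepsilon_K\}$ \cite{Ki,EPW}. Write the Eichler--Shimura class of $h_j$ as $\Omega_j^+\Phi^+(y_j)+\Omega_j^-\Phi^-(y_j)$, and let $\alpha_j$ be its unit root. At $y_j$ and a character $\chi$ of conductor $p^c>1$, the value of $L_p(\bff,\varepsilon)$ is, up to sign,
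\begin{equation}\label{e:mtt}
\alpha_j^{-c}\,\mathfrak G(\bar\chi\varepsilon)\,\frac{L(h_j,\chi\varepsilon,1)}{2\pi i\,\Omega_j^\pm}.
\end{equation}
Here $\mathfrak G$ is the Gauss sum and $\pm$ is the parity of $\chi\varepsilon$.

We define $L_p^\an(x)\in\Lambda$ to be the trivial branch of $L_p(\bff,1)$ at $Y=0$. We let $X_\infty(x)$ be the dual Greenberg Selmer group of $(T,T^+)$ over the cyclotomic $\Z_p$-extension. It is torsion by Lemmas \ref{l:sel} and \ref{l:tors}. Let $L_p^\alg(x)$ be its characteristic series.

\begin{theorem}\label{t:main}
There is $c\in L^\times$ such that $L_p^\an(x)\doteq c\,L_p^\alg(x)$. If $\bar\rho$ is absolutely irreducible, then $L_p^\an(x)\doteq L_p^\alg(x)$.
\end{theorem}

From now on we remove the Euler factors at $\Sigma\smallsetminus\{p\}$ from all $L$-functions, and put
\[\delta(x,\varepsilon)=\frac{L_p(\bff,\varepsilon)|_{Y=0}}{\Delta(T\otimes\varepsilon,T^+\otimes\varepsilon)}.\]
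By Lemma \ref{l:sel}, the trivial branch of $\delta(x,1)$ is $L_p^\an(x)/L_p^\alg(x)$.

\subsection{Kato's divisibility}
We need Ohta's theorem in the following form \cite[\S7 and Proposition 10.1.1]{KLZ}. The ordinary submodule $\bM^+\subset\bM$ has a quotient that is projective over the weight algebra. There is an isomorphism from $\mathbf D(\bM^+)$ to the cuspidal Hecke algebra which interpolates the de Rham classes $\omega_h$ of normalised eigenforms. Here $\mathbf D$ is the integral Dieudonn\'e module of the unramified twist. Let $\omega_\bff\in\Frac\cA$ be the value of the induced linear form on a basis of $\mathbf D(\cT^+)$.

\begin{lemma}\label{l:good}
The function $\omega_\bff$ has neither a zero nor a pole at $Y=0$. If $\bar\rho$ is absolutely irreducible, it is a unit of $\cA$.
\end{lemma}
\begin{proof}
Let $\cA'$ be the completed localisation of $\cA$ at a prime of height one modulo which $\cT$ is absolutely irreducible. It suffices to prove that $\bM^+\otimes\cA'\to\cT^+\otimes\cA'$ is onto.

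Extend scalars to $\cA'$ and pass to the local factor of $\mathbb H$ given by $\bff$. This factor is cuspidal, so $\bM^+$ is free of rank one over it. Let $e$ be the idempotent of $\bff$ in $\mathbb H\otimes\Frac\cA'$, and let $b$ generate the ideal $\{b\in\cA':be\in\mathbb H\}$. We have $\cT=e\bM$, hence $b\cT\subset\bM$. Since $\bM^+$ is saturated in $\bM$ and free over $\mathbb H$,
\[b\,\cT^+\subset\bM^+\cap e(\bM^+\otimes\Frac\cA')=b\,e\bM^+ .\]
Thus $\cT^+=e\bM^+$.
\end{proof}

\begin{proposition}\label{p:kato}
We have $\delta(x,\varepsilon)\in\tL[1/p]$. If $\bar\rho$ is absolutely irreducible, then $\delta(x,\varepsilon)\in\tL$.
\end{proposition}
\begin{proof}
Let $\delta_j$ be the analogous quotient at $y_j$. By Lemma \ref{l:tors}, $\Delta(\cT\otimes\varepsilon,\cT^+\otimes\varepsilon)$ is a quotient of two series that are non-zero at $Y=0$ on each branch. So $\delta_j\to\delta(x,\varepsilon)$ for the Gauss norm. As $\tL$ and $\tL[1/p]$ are complete for this norm, it suffices to treat $\delta_j$. The first assertion is then \cite[Theorem 17.4(2)]{Ka}.

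The integral divisibility \cite[Theorem 17.4(3)]{Ka} requires the periods to be good for a stable lattice. This is the content of Lemma \ref{l:good}, and it is preserved by the twist by $\varepsilon_K$, which is unramified at $p$.

As explained in \cite[\S2.5]{Sk}, Kato's hypothesis on the image is needed only through two of its consequences. The first is residual irreducibility. The second is the existence of $\sigma\in G_{\Q(\mu_{p^\infty})}$ whose coinvariants on the lattice are free of rank one. Since $\bar\rho$ is unramified at $p$, some $\sigma\in G_{\Q(\mu_{p^\infty})}$ has the same image under $\bar\rho$ as complex conjugation. The prime-to-$p$ part of $\sigma$ acts with eigenvalues $1$ and $-1$, as required.
\end{proof}

\subsection{The $p$-adic $L$-function over $K$}
Choose a point $x^\sigma$ as above for each Galois conjugate $f^\sigma$ of $f$, with $x^1=x$. By Lemma \ref{l:tors} we can choose $K$ so that $C_K$ is torsion for all of them.

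Let $\bfg$ be the theta series of the character $\Xi=(1+Z)^{\vartheta/p}$, summed over the ideals prime to $\gp$. This is a Hida family over $\cO[[Z]]$. At $1+Z=\exp(pa')$ it gives the ordinary stabilisation of $g_a$. At $Z=0$ it gives the stabilisation of the Eisenstein series $E_1(1,\varepsilon_K)$. Put $\cR=\cA[[Z]][[\Z_p^\times]]$.

Hida attaches two Rankin--Selberg functions to the pair $(\bff,\bfg)$ \cite{Hi,Lo}:
\[L^\bff\in\cR\otimes\Frac\cA,\qquad L^\bfg\in\cR\otimes\Frac\cO[[Z]].\]
Let $h$ be a newform of weight $k\geq3$ and level prime to $p$ in the family named in the superscript, with unit root $\alpha_h$. Let $h'$ be the form of weight 1 in the other family, with character $\varepsilon'$. For $1\leq s<k$ and $\chi$ of conductor $p^c>1$, the value at $\chi\kappa^{1-s}$ is
\begin{equation}\label{e:hida}
u\cdot\mathfrak G(\bar\chi)^2\Big(\frac{p^{2s-2}}{\alpha_h^2\,\varepsilon'(p)}\Big)^c\,\frac{\Gamma(s)^2\,L(h\otimes h'\otimes\chi,s)}{\pi^{2s}\langle h,h\rangle}.
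\end{equation}
Here $u$ is a unit independent of $\chi$, and $\langle h,h\rangle$ is the unnormalised Petersson norm for $\Gamma_1$ of the level of $h$. The form $h'$ enters only through its $p$-depletion, and need not be cuspidal.

The function $L^\bfg$ is the coefficient of $\bfg$ in a family of ordinary cusp forms of tame level $D$. The cuspidal eigencurve is \'etale over weight space at the stabilisation of $E_1(1,\varepsilon_K)$ \cite[Theorem A]{BDP}. So $L^\bfg$ has no pole along $Z=0$, and we can put
\[\delta_K(x)=\frac{L^\bfg|_{Y=Z=0}}{\Delta_K(T)}.\]
For a fraction of elements of $\tL$ that is non-zero on each branch, write $\mu$ and $\lambda$ for the means of its Iwasawa invariants over the branches, with $\mu(p)=1$.

\begin{proposition}\label{p:K}
Each $\delta_K(x^\sigma)$ is non-zero on every branch, and $\sum_\sigma\lambda(\delta_K(x^\sigma))=0$. The mean over $\sigma$ of $\mu(\delta_K(x^\sigma))$ depends only on $K$ and $p$.
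\end{proposition}
\begin{proof}
Let $\Pi_c$ be the restriction to $G_K$ of $\bigoplus_\sigma\bigoplus_\chi\rho^\sigma\otimes\chi$, where $\chi$ runs over all the characters of conductor $p^c$. Its character is rational. For large $c$ it satisfies {\bf(loc)}. It also satisfies {\bf(reg)}, because a torsion complex is rationally acyclic at all but finitely many points. It satisfies {\bf(bd)} by Lemma \ref{l:bd}.

Put $b_a=\pi^{2a}\langle g_a,g_a\rangle\Omega^{-2a}$, and note that $\mathfrak f(\rho^\sigma\otimes\chi)=2c$. Take $h=g_a$ and $s=a$ in \eqref{e:hida}. Theorem \ref{t:cst} then gives, for $v(a)$ large,
\begin{equation}\label{e:mean}
\operatorname*{mean}_{\sigma,\chi}\ v\left(\frac{L^\bfg(f^\sigma,g_a)(\chi\kappa^{1-a})}{\Delta_K(T^\sigma)(\chi\kappa)}\right)=-v(b_a).
\end{equation}

By Rankin's formula, $b_a$ is a constant times $4^{-a}\,a!\,\pi^{a-1}L(\xi_{2a},a+1)\,\Omega^{-2a}$. Up to a unit, this is a value of Katz's measure \cite[II.4.14]{dS}. So $v(b_a)$ is bounded below.

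Now let $a$ tend to 0. The numerators in \eqref{e:mean} converge, and by this bound none of the limits is zero. Hence $v(b_a)$ has a finite limit, which depends only on $K$ and $p$. Put $\delta=\prod_\sigma\delta_K(x^\sigma)$. For large $c$, the mean of $v(\delta(\chi\kappa))$ equals
\[\mu(\delta)+\frac{\lambda(\delta)}{(p-1)p^{c-2}}.\]
By \eqref{e:mean} it also equals $-\lim v(b_a)$ times the number of conjugates of $f$. This is independent of $c$, and the proposition follows.
\end{proof}

\subsection{Beilinson--Flach elements}
\begin{proposition}\label{p:bf}
There is a non-zero constant $b_K$, depending only on $K$ and $p$, such that
\[\delta(x,1)\,\delta(x,\varepsilon_K)\doteq\omega_\bff(0)^{-2}\,b_K\,\delta_K(x).\]
\end{proposition}
\begin{proof}
Put $\cT_\bfg=\Ind_K^\Q\Xi$. Let $\bT$ be the cyclotomic deformation of $\cT\,\widehat\otimes\,\cT_\bfg$, and let $\bT^{\pm\pm}$ be its four graded pieces at $p$. Let $C^\bff$ and $C^\bfg$ be the complexes defined by $\cT^+\otimes\cT_\bfg$ and by $\cT\otimes\cT_\bfg^+$. Let $C'$ be the complex defined by the sum of these two submodules.

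At $Y=Z=0$, the complex $C^\bff$ is the direct sum of $C(T,T^+)$ and its twist by $\varepsilon_K$. The complex $C^\bfg$ is $C_K(T)$, by Shapiro's lemma and conjugation by $\Gal(K/\Q)$. So both are torsion. Their series $\Delta^\bff$ and $\Delta^\bfg$ are units at the generic points of $Y=Z=0$.

There are exact triangles
\[C^\bff\to C'\to R\Gamma(\Q_p,\bT^{-+}),\qquad C^\bfg\to C'\to R\Gamma(\Q_p,\bT^{+-}).\]
The unramified parts of $\bT^{-+}$ and $\bT^{+-}$ are non-constant in $Z$. So their $H^2$ is pseudo-null, and the Coleman maps $\Col^{-+},\Col^{+-}$ from their $H^1$ to $\cR$ are injective with pseudo-null cokernel \cite[\S8.2]{KLZ}. Computing the determinant of $C'$ from both triangles gives
\begin{equation}\label{e:col}
\Col^{-+}(z)\,\Delta^\bfg\doteq\Col^{+-}(z)\,\Delta^\bff\qquad\text{for } z\in H^1(C')\otimes\Frac\cR .
\end{equation}

The Beilinson--Flach class has trivial image in $H^1(\Q_p,\bT^{--})$ \cite[Proposition 8.1.7]{KLZ}, so it gives such a $z$. We divide it by its smoothing factor and multiply it by the Euler factors at $\Sigma\smallsetminus\{p\}$. The reciprocity law \cite[Theorem 10.2.2]{KLZ} needs no residual hypothesis. Applied in both orders, it reads
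\[\eta_\bff\,\omega_\bfg\Col^{-+}(z)\doteq L^\bff,\qquad\omega_\bff\,\eta_\bfg\Col^{+-}(z)\doteq L^\bfg .\]
Here $\eta_\bff\in\Frac\cA$ is the value on a basis of $\mathbf D(\cT^-)$ of a linear form which interpolates, up to units, the classes $\eta_h$ that pair to 1 with $\omega_h$ under Poincar\'e duality \cite[Proposition 10.1.1]{KLZ}. The elements $\omega_\bfg,\eta_\bfg\in\Frac\cO[[Z]]$ are defined in the same way from $\cT_\bfg$, and do not involve $f$. By \eqref{e:col},
\begin{equation}\label{e:three}
L^\bff\,\Delta^\bfg\doteq\frac{\eta_\bff}{\omega_\bff}\cdot\frac{\omega_\bfg}{\eta_\bfg}\cdot L^\bfg\,\Delta^\bff .
\end{equation}

Comparing \eqref{e:hida} at $s=1$ with \eqref{e:mtt} gives
\[L^\bff(y_j,0)\doteq\frac{\Omega_j^+\Omega_j^-}{\langle h_j,h_j\rangle}\,L_p(\bff,1)(y_j)\,L_p(\bff,\varepsilon_K)(y_j).\]
This is non-zero on every branch, since $k_j\geq3$. By Proposition \ref{p:K} and \eqref{e:three}, the function $\omega_\bfg/\eta_\bfg$ therefore has a finite non-zero value $b_K$ at $Z=0$.

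Write $[\ ,\ ]$ for the Poincar\'e pairing in level $N$, twisted by the Atkin--Lehner operator. Up to a unit, $(\eta_\bff\omega_\bff)(y_j)$ is the coordinate of $\eta_{h_j}\wedge\omega_{h_j}$ on $\Phi^+\wedge\Phi^-$. This coordinate is $[\Phi^+(y_j),\Phi^-(y_j)]^{-1}$. Pairing the Eichler--Shimura class with its conjugate gives $\langle h_j,h_j\rangle\doteq\Omega_j^+\Omega_j^-[\Phi^+(y_j),\Phi^-(y_j)]$. Hence
\[(\eta_\bff\omega_\bff)(y_j)\doteq\frac{\Omega_j^+\Omega_j^-}{\langle h_j,h_j\rangle}.\]
The periods thus cancel in \eqref{e:three}. At $(Y,Z)=(y_j,0)$, for large $j$, we obtain
\[L_p(\bff,1)\,L_p(\bff,\varepsilon_K)\,\Delta^\bfg=u_j\,\omega_\bff^{-2}\,b_K\,L^\bfg\,\Delta^\bff,\qquad u_j\in\tL^\times .\]
All the terms other than $u_j$ converge for the Gauss norm as $j\to\infty$. On the right the limits are non-zero on every branch, by Lemma \ref{l:good} and Proposition \ref{p:K}. So $u_j$ converges to a unit, and the proposition follows.
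\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
By Propositions \ref{p:K} and \ref{p:bf}, each $\delta(x^\sigma,\varepsilon)$ is non-zero on every branch, and
\[\sum_\sigma\big(\lambda(\delta(x^\sigma,1))+\lambda(\delta(x^\sigma,\varepsilon_K))\big)=0 .\]
By Proposition \ref{p:kato}, every branch of every term contributes a non-negative amount. So all the contributions vanish, and $\delta(x,1)$ is a unit of $\tL[1/p]$. This is the first assertion.

Suppose now that $\bar\rho$ is absolutely irreducible. This means that the image of $\rho$ is not an extension of an abelian group by a $p$-group, so it holds for every conjugate of $f$. By Lemma \ref{l:good} and Propositions \ref{p:K} and \ref{p:bf}, the number
\[m_K=\operatorname*{mean}_\sigma\big(\mu(\delta(x^\sigma,1))+\mu(\delta(x^\sigma,\varepsilon_K))\big)\]
does not depend on the residually irreducible form $f$. By Proposition \ref{p:kato}, all the contributions to $m_K$ are non-negative. It therefore suffices to check that $m_K=0$ for one form $f_0$. We choose $f_0$ first, and then take $K$ suitable for both $f$ and $f_0$.

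Let $K'=\Q(\sqrt{1-p})$. The prime $p$ splits in $K'$, and it exceeds the class number and every ramified prime. By class field theory and Chebotarev's theorem, $K'$ has a character with the following properties. Its order is an odd prime other than $p$. Its conductor is a split prime whose norm is not $0$ or $1$ modulo $p$. It takes different values at the two primes above $p$. Let $f_0$ be its theta series, and use the CM families through the conjugates of $f_0$. Let $\Omega'$ be the analogue of $\Omega$ for $K'$.

For the members $h_j$ of these families we use two classical results.
\begin{itemize}
\item Rubin's two-variable Main Conjecture \cite[Theorem 4.1]{Ru}, together with \cite[III.1]{dS}, identifies $\Delta$ for $h_j\otimes\varepsilon$ with the restriction of Katz's measure to the cyclotomic line. Up to a unit, this restriction satisfies \eqref{e:mtt} with both periods $\Omega_j^\pm$ replaced by $(\Omega'/2\pi)^{k_j-1}$.
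\item The congruence series of the family is the class number of $K'$ times the anticyclotomic Katz function \cite{HT,Hi2}. At $h_j$ this says that
\[\frac{\langle h_j,h_j\rangle}{\Omega_j^+\Omega_j^-}\doteq\frac{\langle h_j,h_j\rangle}{(\Omega'/2\pi)^{2k_j-2}} .\]
\end{itemize}
By the first, the quotient $\delta_j$ is on each branch a unit times $(\Omega'/2\pi)^{k_j-1}/\Omega_j^\pm$. Each sign occurs on half of the branches. By the second, $\mu(\delta_j)=0$. Letting $j\to\infty$ gives $m_K=0$.

Hence $\delta(x,1)\in\tL^\times$ for our form $f$, and the theorem is proved. \qed

\end{document}
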